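\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\D}{\mathcal D}
\newcommand{\CG}{\mathcal{CG}}
\newcommand{\EDG}{\mathcal{EDG}}
\newcommand{\M}{\mathcal M}
\newcommand{\PG}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Map}{{\rm Map}}
\newcommand{\rk}{{\rm rk}}

\begin{document}
\title[Rigidity of the electrified disc graph]
{Quasi-isometric rigidity of the electrified disc graph and of the disc set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a handlebody $H$ of genus $g\geq 4$, every
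quasi-isometry of the electrified disc graph is at bounded distance
from the action of a homeomorphism of $H$. The same holds for the set
of discs with the metric of the curve graph. Moreover, every
quasi-isometric embedding of this set into the curve graph of a closed
surface of genus at most $g$ is induced by a surface homeomorphism.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a handlebody of genus $g\geq 2$ with boundary $S$.
A \emph{meridian} is an essential simple closed curve on $S$ which
bounds a disc in $H$. The set $\D=\D(H)$ of isotopy classes of
meridians carries three natural metrics.

The first is the distance $d_\D$ in the \emph{disc graph}, where two
meridians are adjacent if they are disjoint. The second is the distance
$d_{\mathcal E}$ in the \emph{electrified disc graph} $\EDG(H)$, where
two meridians are adjacent if some essential simple closed curve is
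disjoint from both. The third is the restriction of the distance $d_S$
in the curve graph $\CG(S)$. We call $(\D,d_S)$ the \emph{disc set}.
Hempel's distance of a Heegaard splitting \cite{Hem} is the distance
between two such sets. We have $d_S\leq 2d_{\mathcal E}\leq 2d_\D$.
All three metrics are invariant under the group $\Map^\pm(H)$ of
isotopy classes of all homeomorphisms of $H$.

Masur and Schleimer \cite{MS} proved that the disc graph is hyperbolic.
Hamenst\"adt \cite{Ha19,Ha} showed that the disc set is quasi-isometric
to an electrification of $\EDG(H)$. She deduced that $\EDG(H)$ is
hyperbolic and computed its Gromov boundary. Although these two spaces
are obtained from the disc graph by collapsing unbounded subsets, we
show that their large-scale geometry determines the handlebody group.

\begin{theo}\label{rigid}
Let $g\geq 4$ and let $d=d_{\mathcal E}$ or $d=d_S$. Every
quasi-isometry of $(\D,d)$ is at bounded distance from a unique element
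of $\Map^\pm(H)$. The bound depends only on $g$ and the quasi-isometry
constants. If $(\D,d)$ is quasi-isometric to the corresponding space of
a handlebody of genus $g'\geq 2$, then $g'=g$.
\end{theo}

The disc set is far from being coarsely dense in the curve graph
\cite{Hem}. Nevertheless, there is only one way to place it there.

\begin{theo}\label{embed}
Let $g\geq 4$ and let $S'$ be a closed orientable surface of genus
$2\leq g'\leq g$. Every quasi-isometric embedding
$(\D,d_S)\to\CG(S')$ is at bounded distance from the map induced by a
homeomorphism $S\to S'$.
\end{theo}

Both results are special cases of the following statement.

\begin{theo}\label{main}
Let $g\geq 4$, and let $H'$ be a handlebody of genus $2\leq g'\leq g$
with boundary $S'$. Let $\Y$ be $\CG(S')$ or $\EDG(H')$. Suppose that
$\varphi:\D\to\Y$ satisfies
\begin{equation}\label{adm}
d_S(a,b)/K-K\leq d_\Y(\varphi a,\varphi b)\leq K\,d_\D(a,b)
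\qquad(a,b\in\D).
\end{equation}
Then there is a homeomorphism $\psi:S\to S'$, unique up to isotopy,
such that $d_\Y(\varphi a,\psi a)$ is bounded in terms of $g$ and $K$.
If $\varphi$ takes values in $\D(H')$, then $\psi$ extends to a
homeomorphism $H\to H'$.
\end{theo}

We do not obtain quasi-isometric rigidity of the disc graph itself, and
the method does not cover $g\leq 3$. For the disc graph we have the
following consequence.

\begin{coro}\label{disc}
Let $g\geq 4$. No two of the disc graph, the electrified disc graph and
the disc set are quasi-isometric. A quasi-isometry of the disc graph is
at bounded distance from an element of $\Map^\pm(H)$ if and only if it
is also a quasi-isometry for $d_{\mathcal E}$.
\end{coro}

To our knowledge, the earlier rigidity results for graphs of discs all
concern simplicial maps. Korkmaz and Schleimer \cite{KS} determined the
automorphisms of the disc graph, and Hensel \cite{He} determined its
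superinjective maps to the curve graph. See \cite{AHHW} for a survey of
handlebody groups. For the curve graph, quasi-isometric rigidity is due
to Rafi and Schleimer \cite{RS}; see also Bowditch \cite{Bo18}.

From \cite{RS} we take the idea of using paths which avoid a large ball
to produce a Lipschitz map into the marking graph. In \cite{RS} this
map is a quasi-isometry, and rigidity of the mapping class group can be
quoted. Here we only obtain a Lipschitz map with bounded fibres. We
compensate for this by defining it also on mapping classes which do
\emph{not} extend to $H$. They extend to the complement $C$ of $g$ core
curves of $H$, and so they still act on a part of $\D$. The mapping
class group of $C$ contains a product of as many nonabelian free groups
as the rank of the pants graph allows. We show that this forces the
twists which commute with the product to be mapped to twists.
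Such products were used by Bowditch \cite{Bo20} for quasi-isometries of
the pants graph. Hagen and Sisto \cite{HS} study obstructions to their
coarse embeddings.

Section 2 collects the estimates on subsurface projections which we
need. In Section 3 we construct paths of meridians outside of large
balls, and in Section 4 we use them to pass from $\varphi$ to the
marking graph. Section 5 treats products of trees, and Section 6
identifies the images of Dehn twists. The proofs are completed in
Section 7.

\section{Subsurface projections}

In this section the ambient surface is $S'$. A \emph{domain} is a
connected essential subsurface other than a pair of pants. Annuli and
$S'$ itself are allowed. A curve \emph{cuts} a domain $Y$ if its
projection to the curve graph of $Y$ is nonempty. We write
$d_Y(\cdot,\cdot)$ for the diameter of the union of two projections,
and $d_c$ if $Y$ is the annulus about a curve $c$. A non-annular domain
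$X$ of genus $p$ with $q$ boundary circles has complexity
$\xi(X)=3p-3+q$. The maximal number of disjoint non-annular domains in
$X$ is
\[\rk(X)=\lfloor(\xi(X)+1)/2\rfloor .\]

Let $\M$ be the marking graph, which has bounded valence, and let $\PG$
be the pants graph. For two markings, $d_\PG$ denotes the distance
between their pants decompositions. We use the following results.
\begin{enumerate}
\item[(a)] Disjoint curves which cut $Y$, and adjacent markings, have
uniformly close projections to $Y$. If $Y\subsetneq W$, then the
projection to $Y$ coarsely factors through the projection to $W$, and a
geodesic in $\CG(W)$ all of whose vertices cut $Y$ has uniformly
bounded projection to $Y$ \cite{MM}.
\item[(b)] Suppose that $\partial Y$ cuts $W$ and $\partial W$ cuts
$Y$. If $\mu$ is a curve or a marking and $d_W(\mu,\partial Y)$ is
large enough, then $\mu$ cuts $Y$ and $d_Y(\mu,\partial W)$ is
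uniformly bounded \cite{Be}.
\item[(c)] For every large enough threshold, $d_\M$ is comparable, up
to additive and multiplicative constants, to the sum of those $d_Y$
which exceed the threshold. The same holds for $d_\PG$ if annuli are
omitted. There is $A>0$ such that any two markings are joined by a path
of at most $A(d_\M+1)$ moves, of which at most $A(d_\PG+1)$ change the
pants decomposition \cite[Sections 6 and 8]{MM}.
\item[(d)] Any three markings have a \emph{centroid}. This is a marking
whose projection to each domain is uniformly close to a center of the
triangle formed by their three projections \cite{BM11}.
\item[(e)] The pants graph of a non-annular domain $X$ is
quasi-isometric to a ${\rm CAT}(0)$ space, the Weil--Petersson
completion of Teichm\"uller space \cite{Br}. Compact subsets of its
asymptotic cones have covering dimension at most $\rk(X)$ \cite{BM08}.
\end{enumerate}

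By (a) and (b) there is $M>0$ such that for markings $\mu,\nu$ and for
every curve $c$,
\begin{equation}\label{close}
d_c(\mu,\nu)>M\ \Longrightarrow\
d_Y(\mu,c)\leq d_Y(\mu,\nu)+M\quad\text{for all $Y$ cut by $c$.}
\end{equation}

A map from a finitely generated group to $\M$ is \emph{$L$-regular} if
it is $L$-Lipschitz and its fibres have at most $L$ elements (compare
\cite{BST}). A set of markings is \emph{$B$-supported} on a multicurve
$\tau$ if its projection to every domain, except for the annuli about
the curves of $\tau$, has diameter at most $B$.

\begin{lemma}\label{poly}
If $O\subset\M$ is $B$-supported on $\tau$, then a ball of radius $R$
contains at most $C(B)(R+1)^{|\tau|}$ points of $O$. If moreover $O$ is
the image of a regular map $\Z^k\to\M$, then $O$ has unbounded
projection to at least $k$ of the annuli about $\tau$.
\end{lemma}
\begin{proof}
The curve graph of an annulus is quasi-isometric to $\Z$. By (c), two
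points of $O$ with the same twisting numbers about $\tau$ are at a
distance bounded in terms of $B$. This gives the first claim. For the
second, omit from $\tau$ the curves with bounded projection, enlarge
$B$, and compare growth.
\end{proof}

\begin{lemma}\label{subexp}
For every $L$ there is $\epsilon>0$ with the following property. For
all large $r$ and all $\mu\in\M$, at most $e^{r/4}$ markings $\nu$
satisfy $d_\M(\mu,\nu)\leq Lr$ and $d_\PG(\mu,\nu)\leq\epsilon r$.
\end{lemma}
\begin{proof}
Join $\mu$ to $\nu$ by a path as in (c). It has at most $N=A(Lr+1)$
moves, and $q\leq A(\epsilon r+1)$ of them change the pants
decomposition. There are boundedly many choices for each of these $q$
moves. The net effect of the twist moves between them is described by a
vector in $\Z^{t}$, $t=(q+1)\xi(S')$, of $\ell^1$-norm at most $N$.
There are at most $2^t\binom{N+t}{t}$ such vectors. For large $r$, the
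total count is at most $\exp(C\epsilon\log(1/\epsilon)\,r)$, with $C$
independent of $\epsilon<1/2$.
\end{proof}

An \emph{$I$-bundle generator} of $H'$ is the core curve $\gamma$ of
the vertical boundary, for a description of $H'$ as an $I$-bundle over
a surface with connected boundary. Every meridian crosses $\gamma$.
If $\Y=\EDG(H')$, we call $S'$ and the components of $S'-\gamma$, for
all such $\gamma$, the \emph{principal} domains. If $\Y=\CG(S')$, the
only principal domain is $S'$. We need three facts.
\begin{enumerate}
\item[(f)] The distance $d_\Y(a,b)$ is bounded in terms of the supremum
of $d_Y(a,b)$ over the principal domains. For $\EDG(H')$ this is
\cite[Corollary 4.7]{Ha} and its proof, where the number of generators
which contribute is bounded in terms of $d_{S'}(a,b)$.
\item[(g)] If an $I$-bundle generator separates $S'$ into $W^+$ and
$W^-$, then $|d_{W^+}(a,b)-d_{W^-}(a,b)|$ is uniformly bounded for
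meridians $a,b$ \cite[Lemma 12.20]{MS}.
\item[(h)] If every meridian crosses $\gamma$, then $\D(H')$ has
uniformly bounded projection to the annulus about $\gamma$
\cite[Theorem 1.1]{MS}.
\end{enumerate}

\begin{lemma}\label{local}
There is $\kappa>0$, and for each domain $Y$ there is a set
$B(Y)\subset\Y$ of diameter at most $\kappa$, with the following
properties. Vertices outside $B(Y)$ cut $Y$. Adjacent vertices $a,b$
outside $B(Y)$ satisfy $d_Y(a,b)\leq\kappa$. If $Y$ is principal, then
$B(Y)=\emptyset$.
\end{lemma}
\begin{proof}
Adjacent vertices of $\EDG(H')$ are disjoint from a common curve. This
curve is not an $I$-bundle generator, so it cuts a component of
$S'-\gamma$ for every generator $\gamma$. By (a) and (g), the
projections to principal domains are uniformly coarsely Lipschitz on
$\Y$. Put $B(Y)=\emptyset$ for these domains. If $\Y=\EDG(H')$, then by
(h) we can do the same for the annuli about $I$-bundle generators.

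For any other $Y$, let $B(Y)$ be the set of vertices $a$ with
$d_W(a,\partial Y)\leq\kappa_0$ for all principal $W$ cut by
$\partial Y$. Here $\kappa_0$ is a large constant. In the case of
$\EDG(H')$, the multicurve $\partial Y$ cuts a component of $S'-\gamma$
for every generator $\gamma$. So the diameter of $B(Y)$ is bounded by
(f) and (g).

Let $a\notin B(Y)$ and let $b$ be adjacent to $a$. In some principal
domain $W$, the projections of $a$ and $b$ are close to each other and
far from $\partial Y$. Apply (a) if $Y\subset W$, and (b) otherwise.
\end{proof}

This lemma is the step which fails if the target is the disc graph.
There the meridians disjoint from a curve can form an unbounded set.

\section{Paths of handles}

In this section $V$ is a boundary connected sum of $g\geq 3$ solid
tori, or of $g\geq 3$ copies of $T^2\times[0,1]$ along the tori
$T^2\times\{1\}$. Let $S$ be its boundary component of genus $g$.
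Cutting $V$ along a separating essential disc yields two sums of the
same kind with fewer summands.

A \emph{handle} is a one-holed torus $W\subset S$ whose boundary bounds
a disc in $V$. Let $\mathcal T(V)$ be the graph of handles, with edges
given by disjointness.

\begin{lemma}\label{conn}
The graph $\mathcal T(V)$ is connected.
\end{lemma}
\begin{proof}
If $V$ is a handlebody, then its mapping class group is transitive on
handles. Each of Suzuki's generators \cite{Su} either permutes $g$
standard disjoint handles or fixes one of them. So the group preserves
a component of $\mathcal T(V)$.

In the other case every essential disc separates, and there are handles
on both of its sides. Hence the handles disjoint from a given disc span
a connected subgraph. Two disjoint discs are disjoint from a common
handle. The claim follows because the disc graph of $V$ is connected by
surgery.
\end{proof}

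Fix a curve $o$. The \emph{level} $\ell(W)$ of a handle is the minimum
of $d_S(o,c)$ over all curves $c$ in $W$, including $\partial W$.

\begin{lemma}\label{raise}
Let $X$ be the complement of one or two disjoint handles, and let $r$
be the smallest of their levels. Every handle in $X$ whose boundary
lies outside some bounded subset of $\CG(X)$ has level greater than
$r$. If $X$ has genus at least two, then any handle in $X$ can be moved
to such a handle by pushing a prescribed boundary circle of $X$.
\end{lemma}
\begin{proof}
If $o$ does not cut $X$, then $r=0$ and all handles in $X$ have
positive level. Otherwise let $c\subset X$ be a curve with $d_X(o,c)$
large. By (a), a geodesic from $o$ to $c$ contains a curve which does
not cut $X$. This curve lies in one of the given handles, and therefore
$d_S(o,c)>r$.

Pushing a boundary circle does not change the homotopy class in $V$ of
a curve in $X$, so it maps handles to handles. The push along a filling
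loop is pseudo-Anosov on $X$ \cite{Kr}, and a high power of it will do.
\end{proof}

The next proof combines Wright's method of moving paths away from a
base point \cite{Wr} with Schleimer's argument for surfaces with one
puncture \cite{Sc}.

\begin{proposition}\label{end}
Let $g\geq 4$. Any two handles of level at least $R$ are joined by a
path in $\mathcal T(V)$ all of whose vertices have level at least $R$.
\end{proposition}
\begin{proof}
Join the handles by a path, and suppose that its smallest level is
$r<R$. It suffices to find a path with all levels greater than $r$.
By Lemma \ref{raise} we can insert a handle of larger level between any
two consecutive vertices of level $r$. So let $W$ be a vertex of level
$r$. Call a handle \emph{good} if it is disjoint from $W$ and has level
greater than $r$. We have to join any two good handles $U,U'$ through
good handles.

Cap off $S-W$ with a disc. The resulting surface $\hat S$ bounds a sum
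$\hat V$ of genus $g-1$. Capping defines a $1$-Lipschitz map
$\CG(S-W)\to\CG(\hat S)$, and it maps a handle $U$ to a handle
$\hat U$. Any two lifts of a handle of $\hat V$ differ by a push of the
cap. Define levels in $\hat S$ using any base curve. By Lemma
\ref{raise}, all lifts of a handle of sufficiently large level are
good.

Construct a path $U=U_0,U_1,\dots$ as follows. Use Lemma \ref{raise} in
$\hat S$ to choose $\hat U_{i+1}$ disjoint from $\hat U_i$ and of
larger level. Lift it to $S-W-U_i$. Then push $\partial W$ in this
surface until the lift is good, which does not change $\hat U_{i+1}$.

For large $i$, all lifts of $\hat U_i$ and $\hat U_{i+1}$ are good. By
van Kampen's theorem, the group of pushes of the cap is generated by
pushes which fix $U_i$ and pushes which fix $U_{i+1}$. So the orbit of
the edge $(U_i,U_{i+1})$ is connected. Thus $U$ is joined through good
handles to every lift of $\hat U_i$. In the same way, $U'$ is joined to
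every lift of some handle $\hat U'_j$.

By Lemma \ref{conn}, there is a path from $\hat U_i$ to $\hat U'_j$ in
$\mathcal T(\hat V)$. Lift it to a path of handles in $S-W$, and apply
a high power of a pseudo-Anosov push. All vertices of the resulting
path are good, and it connects a lift of $\hat U_i$ to a lift of
$\hat U'_j$.
\end{proof}

\section{From discs to markings}

From now on we assume the hypotheses of Theorem \ref{main}. A constant
is \emph{uniform} if it depends only on $g$ and $K$. Put
\[n=3g-3,\qquad m=\rk(S)=\lfloor(3g-2)/2\rfloor,\qquad k=n-m.\]
We write $T_c$ for the Dehn twist about $c$, and $\T_A$ for the group
generated by the twists about the curves of a multicurve $A$.

Choose disjoint handles $W_1,\dots,W_g$ of $H$, and let
$a_i\subset W_i$ be the non-separating meridian. For $2\leq j\leq g-2$,
choose disjoint curves $e_j$ in $S-\bigcup W_i$ such that $e_j$
separates $W_1,\dots,W_j$ from the other $W_i$. Then
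\[P=\{a_i\}\cup\{\partial W_i\}\cup\{e_j\}\]
is a pants decomposition by meridians. It meets every orbit in $\D$ of
the group $G<\Map^\pm(H)$ of orientation preserving classes. The
multicurve
\[\sigma=\{\partial W_i\}\cup\{e_j\mid j\text{ odd}\}\]
has $k$ components. Its complement consists of $m$ domains of
complexity one and at most one pair of pants.

Let $C$ be the complement in $H$ of open neighborhoods of the cores of
the $g$ solid tori cut off by the curves $\partial W_i$. Let
$\Map(C)<{\rm Mod}(S)$ be the group of orientation preserving mapping
classes which extend to $C$. It preserves the set $\D(C)\subset\D$ of
curves which bound discs in $C$. It contains the twists about these
curves and all mapping classes supported in some $W_i$.

For each $b\in P$ there is a Dehn twist $\gamma_b\in\Map(C)$ about a
curve which crosses $b$ and is disjoint from $P-b$. This is clear for
$b=a_i$ and for $b=e_j$. The curve $b=\partial W_i$ lies in a
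four-holed sphere bounded by two copies of $a_i$ and by two curves
$e,e'\in\D(C)$. Choose a curve $b^*$ there which bounds a pair of pants
with $a_i$ and $e$. Then $b^*$ and $a_i$ cobound an annulus in $C$.
Twisting about this annulus shows that $T_{b^*}T_{a_i}^{-1}$ extends to
$C$, and we take $\gamma_b=T_{b^*}$.

By Lemma \ref{raise}, the set $\D(C)$ is unbounded in $\CG(S)$. So it
contains two curves which fill $S$, and a product of twists about them
is a pseudo-Anosov element $h\in\Map(C)$. Define
\[\Gamma=\langle h,\ T_b,\ \gamma_b\ (b\in P)\rangle<\Map(C),\qquad
\X=G\,\Gamma\subset{\rm Mod}(S).\]
Every $x\in\X$ maps $\D(C)$ into $\D$. Fix finite generating sets of
$G$ and $\Gamma$, and put $o=\partial W_1$ and $o_j=h^jo$.

\begin{proposition}\label{mark}
There are a uniform $L$ and a map $f:\X\to\M$ with the following
properties.
\begin{enumerate}
\item $f$ is $L$-Lipschitz on $G$ and on each coset $x\Gamma$, for
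their word metrics.
\item $d_Y(f(x),\varphi(xo))\leq L$ for every principal domain $Y$.
\item Each fibre of $f$ has at most $L$ elements.
\end{enumerate}
\end{proposition}
\begin{proof}
The curves $o,o_1$ are connected in the disc graph of $C$, and
$j\mapsto o_j$ is a quasi-geodesic in $\CG(S)$. By (\ref{adm}), joining
consecutive points $\varphi(xo_j)$ by geodesics gives a uniform
quasi-geodesic $\lambda_x$ in $\Y$, for every $x\in\X$. It passes
through $v_x=\varphi(xo)$. So there is a uniform $\rho_0$ such that a
set of diameter at most $\kappa$, at distance more than $\rho_0$ from
$v_x$, misses one of the two halves of $\lambda_x$.

Consider pairs $(x,s)$ where either $x\in\X$ and $s$ is a generator of
$\Gamma$, or $x\in G$ and $s$ is a generator of $G$. For these pairs,
$d_\Y(v_x,v_{xs})$ is at most a uniform number $\rho_1$. Put
$\rho=\rho_0+\rho_1$, and choose $R$ with
$R/K-2K>\rho+\rho_1+\kappa$.

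Apply Proposition \ref{end} to $C$ and to $H$. For some large $J$ we
obtain the following paths, all of whose vertices have $d_S$-distance
at least $R$ from $o$. The path $\eta$ joins $o_{-J}$ to $o_J$ in the
disc graph of $C$. For each generator $s$, the path $\eta_s$ joins
$o_J$ to $so_J$ in the disc graph of $H$, and it lies in the disc graph
of $C$ if $s$ is a generator of $\Gamma$. These finitely many paths are
now fixed.

Extend each of the curves
\[\varphi(xo_{-J}),\quad v_x,\quad\varphi(xo_J)\]
to a marking, and let $f(x)$ be a centroid of the three markings.
Whenever two of the curves have close projections to a domain, the
projection of $f(x)$ is close to both. Let $Y$ be a domain and let
$(x,s)$ be a pair as above.

{\sl Case 1:} $B(Y)$ is empty or has distance more than $\rho$ from
$v_x$.

Then $B(Y)$ misses one half of $\lambda_x$. By Lemma \ref{local}, the
projection of $v_x$ to $Y$ is uniformly close to that of one of the
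curves $\varphi(xo_{\pm J})$, and hence to that of $f(x)$. This proves
(2). The same reasoning applies to $xs$. Moreover, $B(Y)$ misses a
geodesic from $v_x$ to $v_{xs}$. So $d_Y(f(x),f(xs))$ is uniformly
bounded.

{\sl Case 2:} $B(Y)$ has distance at most $\rho$ from $v_x$.

Interpolate the images under $\varphi$ of $x\eta$, $xs\eta$ and
$x\eta_s$ by geodesics. These three paths have uniformly bounded
length, and they avoid $B(Y)$ by the choice of $R$. So the four curves
$\varphi(xo_{\pm J})$, $\varphi(xso_{\pm J})$ have uniformly close
projections to $Y$. Again $d_Y(f(x),f(xs))$ is uniformly bounded.

Property (1) now follows from (c). By (2), (f) and (\ref{adm}), there
is a uniform $r$ such that $f(x)=f(y)$ implies $d_S(xo,yo)\leq r$. The
element $h$ is weakly properly discontinuous \cite{BF}. This means that
for some $j$, the set
\[E=\{u\in{\rm Mod}(S)\mid d_S(o,uo)\leq r,\ d_S(o_j,uo_j)\leq r\}\]
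is finite. As $x$ ranges over a fibre of $f$, the marking $f(xh^j)$
stays in a ball of uniform radius, so it takes boundedly many values.
If $x,y$ in this fibre give the same value, then $x^{-1}y\in E$. This
proves (3).
\end{proof}

\section{Products of trees}

Let $\F$ be the free group of rank two. A regular map from $\F^m$ to
$\M$ need not be a quasi-isometric embedding. We first show that it
distorts most products of tripods very little, even after projection to
the pants graph. An \emph{$r$-tripod} in $\F$ is a union of three
geodesics of length $r$ which start at the identity in distinct
directions. We give $\F^m$ the maximum metric.

\begin{lemma}\label{random}
For every $L$ there is $\epsilon>0$ such that the following holds for
all large $r$. For any two $L$-regular maps $F_1,F_2:\F^m\to\M$ there
is a product $Q$ of $m$ $r$-tripods with
\[d_\PG(F_i(t),F_i(t'))\geq\epsilon\, d(t,t')\qquad(i=1,2)\]
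whenever $t,t'\in Q$ and $d(t,t')\geq\sqrt r$.
\end{lemma}
\begin{proof}
Fix three distinct first letters, and extend the $3m$ legs
independently by uniformly random reduced words. Consider two vertices
$t,t'$ of the abstract product of tripods, at distance $d\geq\sqrt r$.
After exchanging them if necessary, some coordinate of $t'$ ends in at
least $d/2-1$ random letters which play no role in $t$.

Condition on all other letters which occur in $t$ and $t'$. Then
$F_i(t)$ is fixed, and $t'$ is uniformly distributed on at least
$3^{d/2-1}$ elements. By Lemma \ref{subexp}, the probability that
$d_\PG(F_i(t),F_i(t'))\leq\epsilon d$ is at most $Le^{d/4}3^{1-d/2}$.
This decays exponentially in $d$. There are at most $(3r+1)^{2m}$ pairs
of vertices, so the probability of any failure tends to zero as
$r\to\infty$.
\end{proof}

Let $\mathsf T$ be the union of three rays joined at their origin $0$.
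Take sequences of maps as in the lemma, with $r_j\to\infty$, and
rescale by numbers $D_j$ with $\sqrt{r_j}\ll D_j\ll r_j$. Then the
restrictions to the products of tripods converge to bi-Lipschitz
embeddings of $\mathsf T^m$ into an asymptotic cone of $\PG$.

\begin{corollary}\label{rank}
For all $L,B$ there is $\rho$ with the following property. Let
$F:\F^m\to\M$ be $L$-regular, and let $X_1,\dots,X_q$ be disjoint
non-annular domains. Suppose that the image of the ball of radius
$\rho$ has projection of diameter at most $B$ to every non-annular
domain which is not contained in any $X_i$. Then
$\sum_i\rk(X_i)\geq m$.
\end{corollary}
\begin{proof}
By (c), the distance $d_\PG$ on the image of this ball is uniformly
comparable to the distance in the product of the pants graphs of the
$X_i$. A sequence of counterexamples with $\rho\to\infty$ would give an
embedded $m$-cube in a product of asymptotic cones of these graphs.
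By (e), such a cube has dimension at most $\sum_i\rk(X_i)<m$.
\end{proof}

The next proposition uses the uniqueness of flats of top dimension, as
in the work of Kleiner and Leeb \cite{KL}.

\begin{proposition}\label{pin}
For every $L$ there is $D_0$ with the following property. If
$F_1,F_2:\F^m\to\M$ are $L$-regular and
$D=\sup_t d_\PG(F_1(t),F_2(t))$ is finite, then $D\leq D_0$.
\end{proposition}
\begin{proof}
Otherwise there are such pairs with $D=D_j\to\infty$. After translation
in $\F^m$, we may assume that their values at the identity are at
distance at least $D_j/2$. Apply Lemma \ref{random} with
$r_j=\lceil D_j^{3/2}\rceil$, and rescale by $D_j$. We obtain
bi-Lipschitz embeddings $u_1,u_2$ of $\mathsf T^m$ into an asymptotic
cone $Z$ of $\PG$. They are at bounded distance from each other, and
$u_1(0)\neq u_2(0)$. By (e), we may equip $Z$ with a bi-Lipschitz
equivalent ${\rm CAT}(0)$ metric.

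Let $E\subset\mathsf T^m$ be a product of $m$ lines. We claim that
$u_1(0)\in u_2(E)$. Suppose not, and let $Q\subset E$ be a large cube
centered at $0$. The maps $u_1|Q$ and $u_2|Q$, together with the
geodesic homotopy between them on $\partial Q$, define a map
$w:S^m\to Z$. Let $A$ be its image.

If $Q$ is large enough, then a small open ball $U\subset Q$ about $0$
has image $u_1(U)$ disjoint from $u_2(Q)$ and from the homotopy. So
$u_1(U)$ is open in $A$. Collapsing its complement gives a map
$\pi:A\to S^m$ such that $\pi w$ has degree $\pm1$. The geodesic cone
over $A$ is compact, hence of dimension at most $m$. Therefore $\pi$
extends over this cone. But $w$ is null-homotopic in the cone, which is
a contradiction.

The intersection of all the sets $E$ is $\{0\}$, and $u_2$ is
injective. So the claim gives $u_1(0)=u_2(0)$, which is absurd.
\end{proof}

For $b\in P-\sigma$, the elements $T_b^2,\gamma_b^2$ generate a free
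group supported in a component of $S-\sigma$. These groups and
$\T_\sigma$ generate a subgroup $\F^m\times\T_\sigma$ of $\Gamma$. By
Proposition \ref{mark}, the map $u\mapsto f(xu)$ on this subgroup is
regular with a uniform constant, for every $x\in\X$. Corollary
\ref{rank} with $X_1=S'$ gives $\rk(S')\geq m$. Hence
\[g'=g.\]

\section{Dehn twists}

The goal of this section is to associate a curve on $S'$ to each
meridian of $H$.

\begin{definition}
A multicurve $A\subset P$ is \emph{exact} if there is a uniform $B$
such that for every $x\in\X$, the set $f(x\T_A)$ is $B$-supported on a
multicurve $\tau(x,A)$ with at most $|A|$ components.
\end{definition}

Let $A$ be exact. By Lemma \ref{poly}, the multicurve $\tau(x,A)$ has
precisely $|A|$ components. They are the curves for which the annular
projection of $f(x\T_A)$ is unbounded. If $u\in\Gamma$ commutes with
$\T_A$, then $f(xt)$ and $f(xut)=f(xtu)$ stay at a distance bounded in
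terms of the word length of $u$ as $t$ ranges over $\T_A$. Therefore
\begin{equation}\label{parallel}
\tau(xu,A)=\tau(x,A)\quad\text{if $u\in\Gamma$ commutes with $\T_A$.}
\end{equation}
Moreover, (\ref{close}) shows that
\begin{equation}\label{near}
d_Y(f(x),c)\leq B+M\quad\text{if $c\in\tau(x,A)$ cuts $Y$.}
\end{equation}

\begin{lemma}\label{sigma}
The multicurve $\sigma$ is exact, and every component of
$S'-\tau(x,\sigma)$ has complexity at most one.
\end{lemma}
\begin{proof}
For $t\in\T_\sigma$, apply Proposition \ref{pin} to the maps
$u\mapsto f(xu)$ and $u\mapsto f(xut)$ on $\F^m$. It shows that the
sets $O_x=f(x\T_\sigma)$, $x\in\X$, have uniformly bounded diameter in
$\PG$. So their non-annular projections are uniformly bounded.

Let $\tau$ be the set of curves for which the annular projection of
$O_x$ has diameter greater than a number $D$. Given $\rho$, we can
choose $D$ so large that these projections have diameter greater than
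$M$ for all the sets $O_{xu}$ with $u\in\F^m$, $|u|\leq\rho$. Consider
a non-annular domain cut by a curve of $\tau$. By (\ref{close}), the
projections of the markings $f(xu)$, $|u|\leq\rho$, to this domain lie
in a set whose diameter is bounded independently of $\rho$.

Let $X_1,\dots,X_q$ be the non-annular domains complementary to the
subsurface filled by $\tau$. By Corollary \ref{rank}, a uniform choice
of $\rho$ and $D$ ensures that $\sum_i\rk(X_i)\geq m$. Two crossing
curves of $\tau$ would fill a non-annular domain disjoint from the
$X_i$, contradicting $\rk(S')=m$. So $\tau$ is a multicurve, and
\[n-|\tau|=\sum_i\xi(X_i)\geq\sum_i\rk(X_i)\geq m.\]
Thus $|\tau|\leq k$, and $\sigma$ is exact. It follows that $|\tau|=k$.
Hence $\xi(X_i)=\rk(X_i)$ for all $i$, which means $\xi(X_i)=1$.
\end{proof}

\begin{lemma}\label{vary}
Let $A\subset P$ be exact and let $b\in A$.
\begin{enumerate}
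\item There is a set $\Omega\subset\langle T_b,\gamma_b\rangle$ of
elements of uniformly bounded length such that for each $x\in\X$, the
map $u\mapsto\tau(xu,A)$ is not constant on $\Omega$.
\item The multicurve $A-b$ is exact.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\gamma=\gamma_b$ and $q=|A|+1$. The curves $b$ and $\gamma b$
cross, so $T_b^2$ and $\gamma T_b^2\gamma^{-1}$ generate a free group.
Hence the $N^q$ elements
\[w=T_b^{2n_1}\,\gamma\,T_b^{2n_2}\,\gamma^{-1}\,T_b^{2n_3}\,\gamma
\cdots T_b^{2n_q}\qquad(1\leq n_i\leq N)\]
are distinct. Let $\Omega$ be the set of all prefixes of these words.

Suppose that $\tau(xu,A)=\tau$ for all $u\in\Omega$. Then each factor
$T_b^{2n_i}$ or $\gamma^{\pm1}$ changes the projection to any domain,
other than the annuli about $\tau$, by a uniformly bounded amount. So
the set of markings $f(xw)$ is $B'$-supported on $\tau$, with $B'$
independent of $N$. Its diameter is $O(N)$, and by Lemma \ref{poly} it
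has $O(N^{q-1})$ elements. For a uniformly large $N$ this contradicts
the bound on the fibres of $f$. This proves (1).

Choose $u,u'\in\Omega$ with $\tau(xu,A)\neq\tau(xu',A)$. Both $u$ and
$u'$ commute with $\T_{A-b}$. So $f(x\T_{A-b})$ lies in a uniform
neighborhood of $f(xu\T_A)$ and also of $f(xu'\T_A)$. It is therefore
uniformly supported on $\tau(xu,A)\cap\tau(xu',A)$, which has at most
$|A|-1$ components.
\end{proof}

\begin{lemma}\label{all}
The pants decomposition $P$ is exact. Hence so is each of its curves.
\end{lemma}
\begin{proof}
Fix $x$ and put $\tau=\tau(x,\sigma)$. For $s\in\sigma$, Lemma
\ref{vary} shows that $\tau(x,\sigma-s)$ is obtained from $\tau$ by
deleting one curve $c(s)$. If $s\neq s'$, then
$\T_\sigma=\T_{\sigma-s}\T_{\sigma-s'}$. By (\ref{parallel}), an
equality $c(s)=c(s')$ would make the projection of $f(x\T_\sigma)$ to
this annulus bounded. Thus $s\mapsto c(s)$ is a bijection
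$\sigma\to\tau$.

Let $X$ be a component of $S'-\tau$ of complexity one. Call a domain
\emph{large} if the projection of $f(x\T_{P-\sigma})$ to it has
diameter greater than $D$. We claim that for a uniform $D$, the domain
$X$ is not large, and at most one curve of $\CG(X)$ has a large
annulus.

Suppose otherwise. Choose $s\in\sigma$ with $c(s)\subset\partial X$,
and let $\Omega$ be given by Lemma \ref{vary} for $A=\sigma$ and $b=s$.
Each $u\in\Omega$ commutes with $\T_{P-s}$. So the projections of
$f(xu\T_{P-\sigma})$ to the large domains have diameter at least $D$
minus a uniform constant. If $D$ is large enough, (\ref{parallel}) and
(\ref{near}) imply that no curve of $\tau(xu,\sigma)$ cuts a large
domain.

Since two distinct curves of $\CG(X)$ fill $X$, no curve of
$\tau(xu,\sigma)$ cuts $X$. By Lemma \ref{sigma}, $X$ is then a
component of $S'-\tau(xu,\sigma)$, and so $c(s)\in\tau(xu,\sigma)$.
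This multicurve also contains $\tau(xu,\sigma-s)=\tau(x,\sigma-s)$.
Hence $\tau(xu,\sigma)=\tau$ for all $u\in\Omega$. This contradiction
proves the claim.

By (\ref{parallel}) and (\ref{near}), the set $f(x\T_{P-\sigma})$ has
uniformly bounded projections to all domains cut by $\tau$. Together
with the claim, this shows that it is uniformly supported on a
multicurve containing $\tau$. Since $\T_P=\T_{P-\sigma}\T_\sigma$ and
$\sigma$ is exact, the same holds for $f(x\T_P)$. A multicurve in $S'$
has at most $n$ components, so $P$ is exact. The last statement follows
by repeated use of Lemma \ref{vary}.
\end{proof}

Call a map $\iota:\D\to\CG(S')$ \emph{edge preserving} if it sends
distinct disjoint meridians to distinct disjoint curves.

\begin{proposition}\label{iota}
There is an edge preserving map $\iota:\D\to\CG(S')$ such that
$d_Y(\varphi a,\iota a)$ is uniformly bounded for all $a\in\D$ and all
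principal domains $Y$ cut by $\iota a$.
\end{proposition}
\begin{proof}
Write $a=xb$ with $x\in G$ and $b\in P$, and put
$\iota a=\tau(x,\{b\})$. Since $xT_b^N=T_a^Nx$, this is the unique
curve for which the annular projection of $\{f(T_a^Nx)\mid N\in\Z\}$ is
unbounded. For any $y\in G$, the distance in $G$ between $T_a^Nx$ and
$T_a^Ny$ does not depend on $N$. So the same description of $\iota a$
holds with $y$ in place of $x$, and $\iota$ is well defined. The
estimate follows from (\ref{near}) and Proposition \ref{mark}(2),
because $d_\D(a,xo)=d_\D(b,o)$ is bounded.

Let $e\neq a$ be a meridian disjoint from $a$. Then $T_e^Nx$ also maps
$b$ to $a$. By (\ref{near}), the markings $f(T_e^Nx)$ have bounded
projection to every annulus which crosses $\iota a$. Thus $\iota e$
does not cross $\iota a$. If $\iota e=\iota a$, then the image of the
regular map $(N_1,N_2)\mapsto f(T_a^{N_1}T_e^{N_2}x)$ would be
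supported on this single curve. This is excluded by Lemma \ref{poly}.
\end{proof}

\section{Rigidity of graphs of discs}

We begin with a version of Hensel's theorem \cite{He} in which the map
is only assumed to be edge preserving.

A \emph{cut system} is a collection of $g$ disjoint curves with
connected complement. Let $\alpha\subset\D$ be a cut system, and denote
by $a^\pm$ the two holes of $S-\alpha$ which correspond to
$a\in\alpha$. A \emph{slide curve} for $a$ is a curve $b$ which bounds
a pair of pants with one of $a^\pm$ and with a hole different from
$a^\pm$. The cut system $(\alpha-a)\cup b$ is called a \emph{slide} of
$\alpha$. Any two cut systems in $\D$ are related by a sequence of
slides. For a multicurve $\beta$, let ${\rm St}(\beta)$ be the set of
curves which do not cross $\beta$. Note that
${\rm St}(\alpha)\subset\D$.

\begin{proposition}\label{comb}
Let $g=g'\geq4$. Every edge preserving map $\iota:\D\to\CG(S')$ is
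induced by a homeomorphism $S\to S'$.
\end{proposition}
\begin{proof}
{\sl Step 1:} $\iota$ maps cut systems to cut systems.

Extend the cut system $\alpha$ to a pants decomposition $Q$ whose dual
graph has no loops and no multiple edges. Then $\iota Q$ is a pants
decomposition. Two curves $a,b\in Q$ which bound a common pair of pants
lie in a five-holed sphere of $S-(Q-\{a,b\})$. All curves in this
sphere are meridians, and its curve graph contains a pentagon.

If $\iota a,\iota b$ did not bound a common pair of pants, the curves
in the complement of $\iota(Q-\{a,b\})$ would span a bipartite graph.
The pentagon cannot map to such a graph. So $\iota$ preserves
adjacency.

Each curve of $Q$ has four neighbors, which is the largest possible
number. Hence the dual graph of $\iota Q$ also has no loops and no
multiple edges, and $\iota$ is an isomorphism of the line graphs. The
dual graphs have $2g-2>4$ vertices. By Whitney's theorem \cite{Wh},
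$\iota$ is induced by an isomorphism between them. In particular, it
preserves complements of spanning trees.

{\sl Step 2:} $\iota$ agrees with a homeomorphism on
${\rm St}(\alpha)$.

Irmak \cite{Ir} proved that every edge preserving self-map of the curve
graph of a sphere with at least five holes is induced by a
homeomorphism. So on $\CG(S-\alpha)$, the map $\iota$ is induced by a
homeomorphism $\psi:S-\alpha\to S'-\iota\alpha$.

If a curve $b$ separates $a^+$ from $a^-$, then $(\alpha-a)\cup b$ is a
cut system. By Step 1, $\psi b$ separates the two holes of $\iota a$.
The only pair of holes which is separated by all such $b$ is
$\{a^+,a^-\}$. So $\psi$ maps this pair to the holes of $\iota a$, and
$\psi$ glues to a homeomorphism $S\to S'$.

Let $\Psi_\alpha$ be the set of isotopy classes of homeomorphisms which
agree with $\iota$ on ${\rm St}(\alpha)$. A mapping class which fixes
${\rm St}(\alpha)$ pointwise is trivial on $S-\alpha$, so $\Psi_\alpha$
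is a coset of $\T_\alpha$.

{\sl Step 3:} There is $\psi_\alpha\in\Psi_\alpha$ which belongs to
$\Psi_\beta$ for every slide $\beta$ of $\alpha$.

Fix $\psi\in\Psi_\alpha$, and let $\beta=(\alpha-a)\cup b$ be a slide.
The pointwise stabilizer of ${\rm St}(\alpha\cup b)$ is
$\T_{\alpha\cup b}$. So there is a unique integer $j(a,b)$ with
$\psi T_a^{j(a,b)}\in\Psi_\beta$. We show that it does not depend on
$b$.

Slide curves for $a$ correspond to arcs from $a^+$ or $a^-$ to one of
the other $2g-2$ holes. Let $b,b'$ correspond to disjoint arcs which
start at $a^+$ and $a^-$, respectively, and end at distinct holes.
Their pairs of pants glue along $a$ to a four-holed sphere. A curve in
this sphere which crosses $a$ is disjoint from both slides. Evaluating
$\iota$ on it gives $j(a,b)=j(a,b')$.

Any two arcs from $a^+$ to the other $2g-2$ holes are joined by a
sequence of such arcs in which consecutive arcs are disjoint; one can
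use a unicorn path \cite{HPW}. By inserting arcs, we may assume that
consecutive arcs end at distinct holes. Then their union does not
separate, and it is disjoint from an arc which joins $a^-$ to a third
one of these holes. It follows that $j(a,b)=j(a)$ for all $b$. We put
$\psi_\alpha=\psi\prod_{a\in\alpha}T_a^{j(a)}$.

{\sl Step 4:} If $\beta=(\alpha-a)\cup b$ is a slide, then
$\psi_\alpha=\psi_\beta$.

The system $\alpha$ is also a slide of $\beta$. So both maps lie in
$\Psi_\alpha\cap\Psi_\beta$, and they differ by an element of
$\T_{\alpha\cap\beta}$. The surface $S-(\alpha\cup b)$ consists of a
pair of pants and a sphere with $2g-1$ holes. Let
$c\in\alpha\cap\beta$. Since $g\geq4$, this sphere contains a curve
$c'$ which encloses one hole of $c$ and one hole of another curve of
$\alpha\cap\beta$. Then $c'$ is a slide curve for $c$ in both $\alpha$
and $\beta$.

Extend $\alpha\cup b\cup c'$ to a pants decomposition, and choose a
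curve which crosses $c$ and no other curve of it. By Step 3, both
$\psi_\alpha$ and $\psi_\beta$ agree with $\iota$ on this curve. So the
exponent of $T_c$ in $\psi_\alpha^{-1}\psi_\beta$ is zero.

Thus $\psi_\alpha$ does not depend on $\alpha$. Every meridian lies in
${\rm St}(\alpha)$ for some cut system $\alpha\subset\D$, and the
proposition follows.
\end{proof}

\begin{lemma}\label{contain}
Let $H_1,H_2$ be handlebodies with boundary $S$. If $\D(H_1)$ lies in a
bounded neighborhood of $\D(H_2)$ in $\CG(S)$, then the identity of $S$
extends to a homeomorphism $H_1\to H_2$.
\end{lemma}
\begin{proof}
It suffices to show that $\D(H_1)\subset\D(H_2)$. Suppose not. Choose a
pants decomposition $Q\subset\D(H_1)$ with the fewest curves in
$\D(H_2)$. Then $Q\not\subset\D(H_2)$. We claim that
$Q\cap\D(H_2)=\emptyset$.

Otherwise some pair of pants has a boundary curve $b\in\D(H_2)$ and
another boundary curve which is not in $\D(H_2)$. The curve $b$ occurs
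only once in its boundary. So $b$ lies in a four-holed sphere of
$S-(Q-b)$ whose fundamental group has non-trivial image in the free
group $\pi_1(H_2)$. In standard generators $x,y,z$, the elements
$xy,yz,xz$ represent simple non-peripheral curves. If all three had
trivial image, then so would $x^2$, and hence so would $x,y,z$. So we
can replace $b$ by a curve in $\D(H_1)-\D(H_2)$. This proves the claim.

By the loop theorem, every pair of pants of $S-Q$ is now
$\pi_1$-injective in $H_2$. Consider the boundary of the universal
cover of $H_2$, which is quasi-isometric to a tree. Curves of $Q$ lift
to quasi-geodesic lines. Two distinct boundary lines of a lifted pair
of pants have non-commuting stabilizers. So they fellow travel only for
a bounded length, and this bound is uniform by cocompactness.

Let $z$ be a simple closed curve which crosses all curves of $Q$ and
twists a large number of times about each of them. A lift of $z$
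alternates between long segments along these lines and arcs of bounded
length which join distinct boundary lines of a lifted pair of pants.
It is a local quasi-geodesic, and hence a global one if the twisting is
large enough. Therefore $z\notin\D(H_2)$.

On the other hand, take $z_0\in\D(H_1)$ far from $Q$ in $\CG(S)$, and
put $z_N=\prod_{c\in Q}T_c^N(z_0)\in\D(H_1)$. By assumption, $z_N$ is
joined to some $z\in\D(H_2)$ by a path of bounded length. All vertices
of this path cross all curves of $Q$. By (a), the curve $z$ twists
$N+O(1)$ times about each of them. For large $N$ this is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We saw in Section 5 that $g'=g$. By Propositions \ref{iota} and
\ref{comb}, there is a homeomorphism $\psi:S\to S'$ such that
$d_{S'}(\varphi a,\psi a)$ is uniformly bounded. If $\varphi$ takes
values in $\D(H')$, then $\psi$ extends to the handlebodies by Lemma
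\ref{contain}. In this case $\psi a$ is a meridian, so it cuts all
principal domains. Proposition \ref{iota} and (f) then give a uniform
bound for $d_\Y(\varphi a,\psi a)$.

For uniqueness, let $u$ be a homeomorphism of $S$ which moves all
meridians a bounded distance in $\CG(S)$. Let $a\in\D$, and let
$z\in\D$ be far from $a$. By (a), the curves
$u(T_a^Nz)=T_{ua}^{\pm N}(uz)$ have unbounded projection to the annulus
about $a$. This is only possible if $ua=a$. So $u$ fixes every
meridian. It then lies in $\T_\alpha$ for every cut system
$\alpha\subset\D$, and hence it is trivial.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rigid} and \ref{embed}]
Since $d_S\leq2d_{\mathcal E}\leq2d_\D$, every quasi-isometric
embedding of $\D$ into $\Y$, for any of the three metrics, satisfies
(\ref{adm}). A map to the disc set of $H'$ is viewed as a map to
$\CG(S')$. So both theorems follow from Theorem \ref{main}. For the
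last statement of Theorem \ref{rigid} in the case $g'>g$, apply
Theorem \ref{main} to a quasi-inverse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{disc}]
Consider a quasi-isometry between two of the three spaces, in the
direction from the larger metric to the smaller one. By Theorem
\ref{main}, it is at bounded distance from an element of
$\Map^\pm(H)$. So the identity would be a quasi-isometry as well. This
is not the case \cite{MS,Ha}. The meridians in a proper thick
subsurface, in the sense of \cite{Ha}, are unbounded for $d_\D$ and
bounded for $d_{\mathcal E}$. The vertical discs for an $I$-bundle
generator are unbounded for $d_{\mathcal E}$ and bounded for $d_S$.

One direction of the second statement is clear. For the other, let
$\varphi$ be a quasi-isometry for both $d_\D$ and $d_{\mathcal E}$. By
Theorem \ref{rigid}, we may assume that $d_S(\varphi a,a)$ is bounded.
Fix three quasi-geodesic rays in the disc graph which start at $o$ and
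are quasi-geodesics with distinct endpoints in $\CG(S)$. Orbits of
pseudo-Anosov elements of $G$ provide such rays.

Let $(z_j)$ be a translate of one of these rays by $x\in G$. Geodesics
in the disc graph are uniform unparametrized quasi-geodesics in
$\CG(S)$ \cite[Sections 19 and 20]{MS}. So a geodesic from $z_j$ to
$\varphi z_j$ stays at bounded $d_S$-distance from $z_j$, and it leaves
every bounded set as $j\to\infty$. Hence $\varphi$ fixes the endpoint
of $(z_j)$ in the Gromov boundary of the disc graph. The point $xo$ is
a coarse center of three such endpoints, with constants independent of
$x$. Therefore $d_\D(\varphi(xo),xo)$ is bounded. Since $Go$ is
coarsely dense in the disc graph, the corollary follows.
\end{proof}

\end{document}
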